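\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{A simple bi-exact group which is not Cartan-rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\CC}{{\mathcal S}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Prob}{\mathop{\mathrm{Prob}}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\begin{abstract}
We show that a finitely generated simple bi-exact group need not be
Cartan-rigid. For one of Le Boudec's groups $\G$ acting on the trivalent tree,
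the crossed product by the Bernoulli shift over the vertices has continuum many
group measure space Cartan subalgebras, no two of them unitarily conjugate.
Moreover, the solid factor $L\G$ has a Cartan subalgebra. Hence weak
amenability cannot be replaced with triviality of the amenable radical in the
theorems of Chifan--Sinclair and Popa--Vaes.
\end{abstract}
\maketitle

\section{Introduction}
A free ergodic measure-preserving action of a countable group $\G$ on a
probability space $X$ gives a type~$\mathrm{II}_1$ factor
$L^\infty(X)\rtimes\G$ with the Cartan subalgebra $L^\infty(X)$. This inclusion
determines the orbit equivalence relation \cite{fm}, so one wants to know when
the factor determines the inclusion. Connes and Jones \cite{cj} found a factor
with two non-conjugate Cartan subalgebras, and Voiculescu \cite{voiculescu}
proved that the free group factors have none. The first uniqueness theorem up
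to unitary conjugacy was obtained by Ozawa and Popa \cite{op1} for profinite
actions of free groups. Two general theorems followed. Let $\G$ be a
non-amenable ICC group which is bi-exact and weakly amenable. Chifan and
Sinclair \cite{cs} proved that $L\G$ has no Cartan subalgebra. Popa and Vaes
\cite{pv1}\cite{pv2} proved that $\G$ is Cartan-rigid, in the sense recalled
below. Characterizing the Cartan-rigid groups is one of the problems on Popa's
list \cite{problems}.

\begin{defn}
A countable group $\G$ is \emph{bi-exact}, or in Ozawa's class $\CC$
\cite{kurosh}, if $\G\times\G$ acts amenably on $\beta\G\setminus\G$ by left
and right translations. A \emph{Cartan subalgebra} of a finite von Neumann
algebra $\MM$ is a maximal abelian subalgebra whose normalizer generates $\MM$.
The group $\G$ is \emph{Cartan-rigid} if, for every free ergodic
probability-measure-preserving action $\G\curvearrowright X$, each Cartan
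subalgebra of $L^\infty(X)\rtimes\G$ is unitarily conjugate to $L^\infty(X)$.
\end{defn}

One cannot simply delete weak amenability from the two theorems. The wreath
product $\Z\wr\mathbb F_2$ is bi-exact \cite{kurosh}, and its base group
generates a Cartan subalgebra of the group factor. Likewise, a compact action
of an infinite abelian normal subgroup can produce a second Cartan subalgebra
in a crossed product, as in the examples of Ozawa--Popa \cite{op2} and
Speelman--Vaes \cite{sv}. In these examples the Cartan subalgebra comes from an
amenable normal subgroup. This leaves the following case of Popa's problem.
\emph{Is a non-amenable bi-exact group Cartan-rigid, and is its group factor
free of Cartan subalgebras, as soon as its amenable radical is trivial?}
As far as we know, neither question has been answered in the literature.

We answer both in the negative. Let $V$ be the vertex set of the trivalent
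tree. We consider a group $\G$ of automorphisms of this tree which is finitely
generated, simple, non-amenable and bi-exact, and whose vertex stabilizers are
locally finite. The shift action $\G\curvearrowright[0,1]^V$ is free and
ergodic. Our main result (Theorem~\ref{thm:ber}) is that the factor
\[
L^\infty([0,1]^V)\rtimes\G
\]
has a one-parameter group of automorphisms $\alpha_t$ such that the Cartan
subalgebras $\alpha_t(L^\infty([0,1]^V))$, $0\le t<\pi/2$, are pairwise not
unitarily conjugate. Thus uniqueness fails already among group measure space
Cartan subalgebras. We also construct a Cartan subalgebra in
$L^\infty(X)\rtimes\G$, not conjugate to $L^\infty(X)$, whenever the action
extends to the closure of $\G$ in the automorphism group of the tree
(Theorem~\ref{thm:car}). When $X$ is a point, this is a Cartan subalgebra of
the solid factor $L\G$ (Corollary~\ref{cor:grp}).

The group $\G$ is not new. It belongs to a family studied by Le Boudec
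\cite{lb1}, to whom finite generation and simplicity are due. He also realized
these groups as lattices in locally compact wreath products \cite{lb3}, from
which bi-exactness can be deduced by \cite{kurosh} and Sako's theorem
\cite{sako}. We include direct proofs of these facts in Section~\ref{sec:tree}.
Our contribution is in Section~\ref{sec:crp}. As in \cite{op2}, the new Cartan
subalgebra is obtained by a Fourier transform. Here, however, the abelian group
is not a subgroup of $\G$, but only a set of coordinates on $\G$ in which the
left translations are affine.

\section{Conventions and Background}\label{sec:pre}
Finite von Neumann algebras have separable predual and come with a faithful
normal tracial state $\tau$. The trace-preserving conditional expectation onto
a subalgebra $\A$ is written $E_{\A}$. For a countable set $I$, we write
$\Prob(I)$ for the probability measures on $I$, with the $\ell_1$-norm.

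We begin with a way to recognize a Cartan subalgebra.

\begin{lem}\label{lem:rec}
Let $\BB$ be an abelian von Neumann subalgebra of a finite von Neumann algebra
$\MM$, and let $\mathcal V\subset\MM$ be a set of partial isometries which is
total in $L^2\MM$. Suppose that for every $v\in\mathcal V\setminus\BB$ the
projections $p=vv^*$ and $q=v^*v$ lie in $\BB$ and satisfy $pq=0$ and
$v\BB v^*=\BB p$. Then $\BB$ is a Cartan subalgebra of $\MM$.
\end{lem}
\begin{proof}
Let $a\in\BB'\cap\MM$ satisfy $E_{\BB}(a)=0$. For
$v\in\mathcal V\setminus\BB$, we have
$\tau(v^*a)=\tau(qv^*pa)=\tau(v^*apq)=0$. Hence $a$ is orthogonal to
$\mathcal V$, and $a=0$. So $\BB$ is maximal abelian. For the same $v$, the
unitary $w=v+v^*+1-p-q$ normalizes $\BB$, and $v=pw$. The von Neumann algebra
generated by the normalizer is therefore dense in $L^2\MM$, and so equals $\MM$.
\end{proof}

Let $\BB=L^\infty(\Omega)\subset\MM$ be a Cartan subalgebra. Its equivalence
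relation $\RR$ on $\Omega$ is generated by the partial transformations induced
by any countable family of normalizing partial isometries which, together with
$\BB$, generates $\MM$. Feldman and Moore represent $\MM$ by matrices over
$\RR$. Entrywise multiplication by $e^{itc}$ gives the following.

\begin{lem}[\cite{fm}]\label{lem:fm}
Let $c\colon\RR\to\mathbb R$ be a Borel function such that
$c(\omega_1,\omega_3)=c(\omega_1,\omega_2)+c(\omega_2,\omega_3)$. Then there is
a one-parameter group of automorphisms $\alpha_t$ of $\MM$ such that
\[
\alpha_t(u)=e^{itc(\,\cdot\,,\,\theta(\cdot))}\,u
\]
whenever $u\in\MM$ is a unitary normalizing $\BB$ and $ubu^*=b\circ\theta$ for
$b\in\BB$.
\end{lem}

To distinguish Cartan subalgebras, we use the easy half of Popa's intertwining
criterion.

\begin{lem}[\cite{popa}]\label{lem:popa}
Let $\MM=\A\rtimes\G$ be a crossed product by a trace-preserving action.
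Suppose that a von Neumann subalgebra $\QQ\subset\MM$ contains elements
$b_na_n$, where $a_n\in\A$ and $b_n\in L\G$ are unitaries and $b_n\to0$ weakly.
Then no unitary conjugate of $\QQ$ is contained in $\A$.
\end{lem}
\begin{proof}
For canonical unitaries $u_g,u_h\in L\G$, we have
\[
E_{\A}(u_gb_na_nu_h)=\tau(u_gb_nu_h)\,u_h^*a_nu_h,
\]
which tends to zero. By $\A$-bimodularity and Kaplansky's density theorem,
$\|E_{\A}(xb_na_ny)\|_2\to0$ for all $x,y\in\MM$. If $u\QQ u^*\subset\A$, this
fails for $x=u$ and $y=u^*$.
\end{proof}

Finally, we record a standard test for bi-exactness
(cf.\ Chapters 5 and 15 of \cite{bo}).

\begin{lem}\label{lem:bie}
Let a countable group $\G$ act on a locally finite tree with vertex set $V$ and
with amenable vertex stabilizers. If there is a map $\mu\colon\G\to\Prob(V)$
such that $\lim_{g\to\infty}\|\mu_{sgt}-s\mu_g\|=0$ for all $s,t\in\G$, then
$\G\in\CC$.
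\end{lem}
\begin{proof}
Fix a finite set $\Sigma\subset\G$, a number $\delta>0$ and a vertex $o$. For
$v\in V$, let $v_k$ be the vertex of the geodesic $[o,v]$ at distance
$\min\{k,d(o,v)\}$ from $o$, and let $\zeta_v$ be the average of the point
masses at $v_0,\ldots,v_{n-1}$. Moving $o$ to a neighbor changes $\zeta_v$ by
at most $2/n$. So, for $n$ large, $\|s\zeta_v-\zeta_{sv}\|<\delta$ for all
$s\in\Sigma$ and $v\in V$. All the $\zeta_v$ are supported in one finite set
$V'$.

Write $v=g_v\bar v$, where $\bar v$ is a chosen representative of the orbit of
$v$. Let $p_v\in\Prob(\G)$ be the translate by $g_v$ of the uniform measure on
a F{\o}lner set of the stabilizer of $\bar v$. If these F{\o}lner sets are
sufficiently invariant, then $\|sp_v-p_{sv}\|<\delta$ for $s\in\Sigma$ and
$v\in V'$. The measures
\[
m_g=\sum_{v,v'\in V}\mu_g(v)\zeta_v(v')p_{v'}\in\Prob(\G)
\]
are supported in one finite set, and
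$\limsup_{g\to\infty}\|m_{sgt}-sm_g\|\le2\delta$ for $s\in\Sigma$ and $t\in\G$.
Hence $g\mapsto m_g\otimes m_{g^{-1}}$ extends to a continuous map
$\beta\G\to\Prob(\G\times\G)$. On $\beta\G\setminus\G$, this map is equivariant
under $\Sigma\times\Sigma$ up to $4\delta$.
\end{proof}

\section{Tree Automorphisms}\label{sec:tree}
Let $T$ be the trivalent tree, $V=V_0\sqcup V_1$ the bipartition of its
vertices and $E$ its set of edges. Let $G$ be the locally compact group of
automorphisms of $T$ which preserve $V_0$ and $V_1$. We fix $e_0\in E$ and
denote its stabilizer by $U$. This is a compact open subgroup of $G$. For an
edge $e$ with an endpoint $v$, the \emph{half-tree} $T(v,e)$ is the component
of $v$ after $e$ is removed. It is a binary tree with root $v$. Every
$g\in G\setminus\{1\}$ moves some end of $T$, and hence maps some half-tree to
a disjoint one.

We regard the power set $2^V$ as a compact abelian group, with symmetric
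difference written as $+$. Let $N\subset2^V$ be the subgroup of finite sets,
and let $N_0\subset N$ consist of those which meet both $V_0$ and $V_1$ in an
even number of points. Both subgroups are $G$-invariant and dense. We put
$\ip{S,z}=(-1)^{|S\cap z|}$ whenever one of $S,z\in2^V$ is finite.

Fix a cyclic order of the three edges at each vertex. For $g\in G$, let
$\sigma(g)\in2^V$ be the set of those $v$ for which $g$ reverses the cyclic
order in mapping the edges at $g^{-1}v$ to the edges at $v$. Then
\begin{equation}\label{eq:coc}
\sigma(gh)=\sigma(g)+g\sigma(h)
\quad\mbox{and}\quad
\sigma(g^{-1})=g^{-1}\sigma(g).
\end{equation}

\begin{lem}\label{lem:coo}
The map $g\mapsto(\sigma(g),ge_0)$ is a homeomorphism from $G$ onto
$2^V\times E$. The functions $u\mapsto\ip{\sigma(u^{-1}),F}$, $F\in N$, form an
orthonormal basis of $L^2(U)$.
\end{lem}
\begin{proof}
Let $(S,e)\in2^V\times E$. The condition $ge_0=e$ determines $g$ on the
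endpoints of $e_0$. Once $g$ is defined on a vertex $v$ and one edge at $v$,
there are two ways to extend it to the other two edges, and exactly one of them
reverses the cyclic order. We must take that one if and only if $gv\in S$. By
induction on the distance from $e_0$, there is a unique $g\in G$ with
$(\sigma(g),ge_0)=(S,e)$. The map is continuous and sends each compact open
coset $gU$ onto $2^V\times\{ge_0\}$, so it is a homeomorphism.

By \eqref{eq:coc}, the homeomorphism $\sigma\colon U\to2^V$ turns the left
translations into affine maps, which preserve the Haar measure of $2^V$. Hence
it identifies the two Haar measures. The second assertion follows, because the
characters of $2^V$ form an orthonormal basis and the Haar measure of $U$ is
invariant under inversion.
\end{proof}

We define subgroups $H\subset\G\subset\tG$ of $G$ by
\[
H=\sigma^{-1}(\{\emptyset\}),\qquad
\G=\sigma^{-1}(N_0),\qquad
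\tG=\sigma^{-1}(N).
\]
\emph{From now on, $\G$ denotes this group.} By Lemma~\ref{lem:coo}, it is
countable and dense in $G$. It is the kernel of the surjective homomorphism
$\chi\colon\tG\to(\Z/2)^2$ which records the parities of $|\sigma(g)\cap V_i|$.
The group $H$ acts freely and transitively on $E$, so that $H\cong\Z/3*\Z/3$.
In the notation of \cite{lb1}, $\G$ has index eight in
$G(\mathrm{Alt}(3),\mathrm{Sym}(3))$.

\begin{prop}[\cite{lb1}]\label{prp:sim}
The group $\G$ is finitely generated, non-amenable and simple.
\end{prop}
\begin{proof}
Let $s(v,e)\in\tG$ be the unique element of $G$ which fixes the edge $e\ni v$
and has $\sigma(s(v,e))=\{v\}$. It is an involution supported in $T(v,e)$, and
$hs(v,e)h^{-1}=s(hv,he)$ for $h\in H$. The product of two different such
involutions at $v$ generates the stabilizer of $v$ in $H$. If $g\in\tG$ and
$v\in\sigma(g)$, then $|\sigma(s(v,e)g)|=|\sigma(g)|-1$ by \eqref{eq:coc}.
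Therefore $\tG$ is generated by the $s(v,e)$, and also by $H$ and two of them.
So $\G$ is finitely generated. It is non-amenable because it contains $H$.

Let $L$ be a normal subgroup of $\G$ containing some $g\neq1$. Choose a
half-tree $T'$ disjoint from $gT'$. If $a,b\in\G$ are supported in $T'$, then
$[a,b]=[[a,g],b]\in L$, where $[a,b]=aba^{-1}b^{-1}$. Choose three disjoint
half-trees $T_1,T_2,T_3\subset T'$. Given $a,b\in\tG$ supported in $T_1$, there
are $a',b'\in\tG$ supported in $T_2$ and $T_3$ respectively with
$\chi(a')=\chi(a)$ and $\chi(b')=\chi(b)$. Then $[a,b]=[aa',bb']\in L$. Every
half-tree can be moved into $T_1$ by $H$. Hence $L$ contains the normal
subgroup $L_0$ of $\tG$ generated by the commutators of pairs of elements
supported in a common half-tree.

If $T(v,e)$ is properly contained in $T(w,f)$ and $a=s(w,f)$, then
$as(v,e)a=s(av,ae)$ by \eqref{eq:coc}. Thus $s(v,e)$ and $s(av,ae)$ agree
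modulo $L_0$. The case $d(v,w)=1$ shows that the three elements $s(v,\{v,w\})$,
where $v$ is adjacent to $w$, have a common image $r_w$ in $\tG/L_0$. The case
$d(v,w)=2$ shows that $r_{w'}=r_{w''}$ for any two neighbors $w',w''$ of $w$.
So $\tG/L_0$ is generated by two elements of order at most two, one for each
$V_i$. They commute, having representatives with disjoint supports. Thus $L_0$
has index at most four in $\tG$. Since $L_0\subset L\subset\G$, we get $L=\G$.
\end{proof}

As in Ozawa's treatment of wreath products \cite{kurosh}, we prove
bi-exactness by spreading a probability measure over a finite set attached to
each group element.

\begin{prop}\label{prp:bie}
The group $\G$ is bi-exact.
\end{prop}
\begin{proof}
The elements $g\in\G$ which fix a vertex $v$ and have $\sigma(g)$ inside a
given ball around $v$ form a finite group. Hence the vertex stabilizers are
locally finite.

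Let $K(g)$ be the vertex set of the smallest subtree containing $e_0$, $ge_0$
and $\sigma(g)$, and let $\mu_g$ be the uniform probability measure on $K(g)$.
Only finitely many subtrees of a given size contain $e_0$, so
$|K(g)|\to\infty$ as $g\to\infty$ by Lemma~\ref{lem:coo}. Let $s,t\in\G$ and
put $J=K(s)\cup sgK(t)$. Both $J\cup sK(g)$ and $J\cup K(sgt)$ are connected,
and both contain the edges $e_0$, $se_0$, $sge_0$ and $sgte_0$. Since
\[
\sigma(sgt)=\sigma(s)+s\sigma(g)+sg\sigma(t),
\]
the first set contains $K(sgt)$ and the second contains $sK(g)$. The symmetric
difference of $K(sgt)$ and $sK(g)$ therefore has at most $|K(s)|+|K(t)|$
points. So $\|\mu_{sgt}-s\mu_g\|\to0$, and Lemma~\ref{lem:bie} applies.
\end{proof}

The dual group of $N_0$ is $Z=2^V/P$, where $P=\{\emptyset,V_0,V_1,V\}$. The
group $G$ acts on $Z$ by automorphisms, and $N$ acts freely on $Z$ by
translations. We need to know that a random point of $Z$ has no symmetries,
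even modulo $N$.

\begin{lem}\label{lem:fre}
There is a conull Borel set $Z_0\subset Z$, invariant under $G$ and $N$, such
that $gz\notin z+N$ for all $z\in Z_0$ and $g\in G\setminus\{1\}$.
\end{lem}
\begin{proof}
Call $z\in2^V$ \emph{bad} if there are disjoint half-trees $T'$ and $T''$, an
element $p\in P$, and an isomorphism of rooted trees $T'\to T''$ which carries
$z\cap T'$ to $(z+p)\cap T''$. For fixed $T'$, $T''$ and $p$, this is a closed
condition on $z$. Let $q_n$ be the probability that two independent uniform
subsets of the rooted binary tree with $n$ levels are related by an
automorphism. Then $q_1=1/2$ and $q_{n+1}\le\frac12\cdot2q_n^2$, so $q_n\to0$.
Hence the bad points form a Borel null set.

This set is invariant under $G$ and $P$. It is also invariant under $N$,
because we may shrink $T'$ until it and its image miss a given finite set. Let
$Z_0$ be the image in $Z$ of its complement. If $g\neq1$ and $gz=z+F+p$ in
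$2^V$ with $F\in N$ and $p\in P$, choose a half-tree $T'$ such that $gT'$
misses both $T'$ and $F$. This shows that $z$ is bad.
\end{proof}

\section{Crossed Products}\label{sec:crp}
Let $G$ act in a Borel and measure-preserving way on a standard probability
space $X$, which may be a single point. On $L^2(X\times\G)$, consider the
multiplication algebra $L^\infty(X)\otimes1$ and the unitaries
\[
(u_\gamma\xi)(x,g)=\xi(\gamma^{-1}x,\gamma^{-1}g),\qquad\gamma\in\G.
\]
They generate the crossed product in its standard form. We work with the
commutant $\MM$, which is another copy of $L^\infty(X)\rtimes\G$. It is
generated by the algebra $\A$ of multiplication operators
$(x,g)\mapsto f(g^{-1}x)$, $f\in L^\infty(X)$, and by the right translations of
$\G$. We write $L\G\subset\MM$ for the algebra generated by the latter. The
indicator function $\xi_0$ of $X\times\{1\}$ is a cyclic trace vector for
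$\MM$.

By Lemma~\ref{lem:coo}, we may identify $\G$ with $N_0\times E$. Left
translation becomes $\gamma(S,e)=(\sigma(\gamma)+\gamma S,\gamma e)$. The
Fourier transform
\[
\widehat\xi(x,z,e)=\sum_{S\in N_0}\xi(x,S,e)\ip{S,z}
\]
identifies $L^2(X\times\G)$ with $L^2(W)$, where $W=X\times Z_0\times E$ and
$E$ has the counting measure. Let $G$ act diagonally on $W$. In this picture
$\xi_0$ is the indicator function of $X\times Z_0\times\{e_0\}$, and
\begin{equation}\label{eq:lef}
(u_\gamma\xi)(\gamma w)=\ip{\sigma(\gamma),\gamma z}\,\xi(w)
\quad\mbox{for }w=(x,z,e)\in W.
\end{equation}
Since $U$ is compact, $\Omega=W/G=(X\times Z_0)/U$ is a standard probability
space. Let $\BB=L^\infty(\Omega)$ act on $L^2(W)$ by multiplication. It
commutes with $L^\infty(X)\otimes1$ and, by \eqref{eq:lef}, with every
$u_\gamma$. Thus $\BB\subset\MM$. The functions which do not depend on $x$ form
a subalgebra $\BB_0\subset\BB$. The case where $X$ is a point shows that
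$\BB_0\subset L\G$.

We write $(x,z,e)\sim(x',z',e')$ if $x=x'$ and $z'\in z+N$. This is a countable
measure-preserving Borel equivalence relation on $W$, and $G$ permutes its
classes. By Lemma~\ref{lem:fre},
\begin{equation}\label{eq:fre}
gw\sim w\ \Longrightarrow\ g=1\qquad(g\in G,\ w\in W).
\end{equation}
In particular, $G$ acts freely on $W$. Let
$\RR=\{(Gw,Gw') : w\sim w'\}$ be the induced equivalence relation on $\Omega$.

\begin{thm}\label{thm:car}
The algebra $\BB$ is a Cartan subalgebra of $\MM=L^\infty(X)\rtimes\G$, and its
equivalence relation is $\RR$. No unitary conjugate of $\BB$ is contained in
$\A=L^\infty(X)$.
\end{thm}
\begin{proof}
The free Borel action of the compact group $U$ on $W$ has a Borel transversal
$Y$. The map $(u,y)\mapsto uy$ identifies $U\times Y$ with $W$. By invariance,
the measure on $W$ becomes the product of the Haar measure and a
$\sigma$-finite measure on $Y$.

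Fix $F\in N$. For $y=(x,z,e)\in Y$, put
\[
\theta_F(y)=(x,z+F,e_0).
\]
The union of the $G$-orbits which meet a given $\sim$-class is a countable
union of $U$-orbits. Hence the maps $y\mapsto Gy$ and $y\mapsto G\theta_F(y)$
from $Y$ to $\Omega$ are countable-to-one. By \eqref{eq:fre}, they agree at $y$
only if $F=\emptyset$ and $e=e_0$. We apply the Lusin--Novikov theorem
\cite[18.10]{kechris} and then refine by a countable separating family of Borel
sets in $\Omega$. This partitions $Y$ into countably many Borel sets $D$ such
that both maps are injective on $D$ and one of the following holds:
\begin{enumerate}
\item[(a)] $F=\emptyset$ and $D\subset X\times Z_0\times\{e_0\}$;
\item[(b)] $GD\cap G\theta_F(D)=\emptyset$.
\end{enumerate}
Every Borel subset of such a set $D$ has the same properties.

For such a pair $(D,F)$, define $\theta\colon GD\to W$ by
$\theta(gy)=g\theta_F(y)$. This is a well-defined, injective, $G$-equivariant
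Borel map. It preserves the measure because $\theta(w)\sim w$. Hence the
formula
\[
(v\xi)(gy)=\ip{\sigma(g^{-1}),F}\,\xi(g\theta_F(y))
\qquad(g\in G,\ y\in D),
\]
with $v\xi=0$ off $GD$, defines a partial isometry $v=v(D,F)$ on $L^2(W)$. The
sign makes sense for every $g\in G$ because $F$ is finite. The projections
$vv^*$ and $v^*v$ are the indicator functions of $GD$ and $G\theta_F(D)$. They
lie in $\BB$, and $vbv^*=(b\circ\theta)vv^*$ for $b\in\BB$. In case (a), we
have $v\in\BB$.

We claim that $v\in\MM$. It commutes with $L^\infty(X)\otimes1$ since $\theta$
does not change the first coordinate. Let $\gamma\in\G$, $g\in G$ and
$y=(x,z,e)\in D$. By \eqref{eq:lef},
\begin{align*}
(u_\gamma v\xi)(\gamma gy)
&=\ip{\sigma(\gamma),\gamma gz}\ip{\sigma(g^{-1}),F}\,\xi(g\theta_F(y)),\\
(vu_\gamma\xi)(\gamma gy)
&=\ip{\sigma(g^{-1}\gamma^{-1}),F}\ip{\sigma(\gamma),\gamma g(z+F)}\,
\xi(g\theta_F(y)).
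\end{align*}
By \eqref{eq:coc}, we have
$\sigma(g^{-1}\gamma^{-1})=\sigma(g^{-1})+(\gamma g)^{-1}\sigma(\gamma)$, and so
\[
\ip{\sigma(g^{-1}\gamma^{-1}),F}
=\ip{\sigma(g^{-1}),F}\ip{\sigma(\gamma),\gamma gF}.
\]
Thus $u_\gamma v\xi$ and $vu_\gamma\xi$ agree on $GD$. Both vanish elsewhere,
and the claim follows.

The last coordinate of $g\theta_F(y)$ is $ge_0$, which equals $e_0$ exactly
when $g\in U$. Therefore, on $W=U\times Y$,
\[
(v(D,F)\xi_0)(uy)=\ip{\sigma(u^{-1}),F}\,1_D(y).
\]
By Lemma~\ref{lem:coo}, these vectors are total in $L^2(W)=L^2\MM$ as $F$ and
$D$ vary. Now Lemma~\ref{lem:rec} shows that $\BB$ is a Cartan subalgebra.
Every pair $w\sim w'$ is a $G$-translate of a pair $(y,\theta_F(y))$: first
move the last coordinate of $w'$ to $e_0$, and then move $w$ into $Y$ by an
element of $U$. So the relation generated by the maps $\theta$ on $\Omega$ is
$\RR$.

The infinite simple group $\G$ is ICC. When $X$ is a point, we have just shown
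that $\BB_0$ is maximal abelian in the type~$\mathrm{II}_1$ factor $L\G$. Hence
$\BB_0$ is diffuse and contains a weakly null sequence of unitaries. The last
assertion follows from Lemma~\ref{lem:popa} with $a_n=1$.
\end{proof}

Recall that a finite von Neumann algebra is \emph{solid} if each of its diffuse
subalgebras has an injective relative commutant.

\begin{cor}\label{cor:grp}
The group factor $L\G$ of the finitely generated simple bi-exact group $\G$ is
solid and has a Cartan subalgebra.
\end{cor}
\begin{proof}
The von Neumann algebra of a group in $\CC$ is solid by Ozawa's theorem
\cite{solid}\cite{kurosh}. The Cartan subalgebra is $\BB_0$.
\end{proof}

We now take $X=[0,1]^V$ with the product of Lebesgue measures and the shift
action of $G$. We discard the null set of non-injective functions, after which
the action is free. It is ergodic for $\G$, since every $\G$-orbit in $V$ is
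infinite. So $\MM$ is a type~$\mathrm{II}_1$ factor and $\A$ is a Cartan
subalgebra. We use $\BB$ to deform $\A$.

\begin{thm}\label{thm:ber}
Let $\A=L^\infty([0,1]^V)$ and $\MM=\A\rtimes\G$. There is a one-parameter
group of automorphisms $\alpha_t$ of $\MM$ such that no two of the Cartan
subalgebras $\alpha_t(\A)$, $0\le t<\pi/2$, are unitarily conjugate. In
particular, $\G$ is not Cartan-rigid.
\end{thm}
\begin{proof}
Let $\Pi\subset N_0$ be the set of pairs of vertices at distance two. For
$w=(x,z,e)\sim w'=(x,z',e')$, put
\[
c(w,w')=\sum_{S\in\Pi}\bigl(\ip{S,z}-\ip{S,z'}\bigr).
\]
Only finitely many terms are non-zero, and $c$ is a $G$-invariant additive
cocycle. By \eqref{eq:fre}, an element of $\RR$ determines a pair $w\sim w'$ up
to the diagonal action of $G$. Hence $c$ descends to a Borel cocycle on $\RR$.
Let $\alpha_t$ be the automorphisms given by Theorem~\ref{thm:car} and
Lemma~\ref{lem:fm}. It suffices to show that $\alpha_t(\A)$ is not unitarily
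conjugate to $\A$ when $0<t<\pi/2$.

A point $x\in X$ orders the three neighbors of each vertex by their values. Let
$\varepsilon(x)\in2^V$ be the set of vertices at which the resulting cyclic
order differs from the fixed one. Then
$\varepsilon(gx)=\sigma(g)+g\varepsilon(x)$ for $g\in G$. For $n\geq2$, let
$F_n(e)$ be the set of vertices at distance $n$ from the edge $e$, and let
$a_n\in\A$ be the unitary given by the function
$x\mapsto\ip{\varepsilon(x),F_n(e_0)}$. For $g=(S,e)\in\G$, we have
\[
\ip{\varepsilon(g^{-1}x),F_n(e_0)}
=\ip{g^{-1}(S+\varepsilon(x)),F_n(e_0)}
=\ip{S+\varepsilon(x),F_n(e)}.
\]
After the Fourier transform, $a_n$ is therefore the operator
\[
(a_n\xi)(x,z,e)=\ip{\varepsilon(x),F_n(e)}\,\xi(x,z+F_n(e),e).
\]
The map $(x,z,e)\mapsto(x,z+F_n(e),e)$ commutes with $G$, so $a_n$ normalizes
$\BB$. By Lemma~\ref{lem:fm}, $\alpha_t(a_n)=b_na_n$, where
\[
b_n(x,z,e)=\prod_{S\in\Pi,\ |S\cap F_n(e)|=1}\exp\bigl(2it\ip{S,z}\bigr).
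\]
This function does not depend on $x$. So $b_n$ is a unitary in
$\BB_0\subset L\G$.

Restriction to $e=e_0$ embeds $\BB_0$ into $L^\infty(2^V)$, preserving the
trace. All vertices which occur in the above product are within distance $n+2$
of $e_0$. Each vertex of $F_{n+2}(e_0)$ occurs in exactly one factor, where it
is paired with a vertex of $F_n(e_0)$. Integrating over the coordinate at that
vertex replaces the factor with $\cos2t$. Thus, if $\varphi\in L^\infty(2^V)$
depends only on the coordinates within distance $n+1$ of $e_0$, then
\[
\Bigl|\int b_n\varphi\,\Bigr|\le|\cos2t|^{|F_{n+2}(e_0)|}\,\|\varphi\|_\infty.
\]
Since $|\cos2t|<1$, we conclude that $b_n\to0$ weakly. Now
Lemma~\ref{lem:popa} applies to $\QQ=\alpha_t(\A)$.
\end{proof}

\begin{rem}
The factor in Theorem~\ref{thm:ber} is itself a group factor, namely that of
the permutational wreath product $(\bigoplus_V\Z)\rtimes\G$.

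The Cartan subalgebra of $L\G$ can be written down in the group ring. For
$S\in N_0$, let $t_S\in\G\cap U$ be the element with $\sigma(t_S)=S$. If
$O\subset N_0$ is a $U$-orbit, which is necessarily finite, then right
multiplication by $\sum_{S\in O}t_S$ acts on $\ell_2(N_0\times\{ge_0\})$ as
convolution by the indicator function of $gO$. These orbit sums generate
$\BB_0$. They lie in the group ring of a locally finite edge stabilizer.

The group $\G$ has torsion, and it is not $C^*$-simple by Le Boudec's theorem
\cite{lb2}. Our argument does not decide whether $C^*$-simple bi-exact groups
are Cartan-rigid. Nor does it answer Popa's question \cite{problems} whether
strong solidity of $L\G$ implies Cartan-rigidity of $\G$, since by
Corollary~\ref{cor:grp} our factor $L\G$ is not strongly solid.
\end{rem}

\begin{thebibliography}{99}
\bibitem{bo} N.~P. Brown and N. Ozawa,
\emph{$C^*$-algebras and finite-dimensional approximations},
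Grad. Stud. Math. 88, Amer. Math. Soc., 2008.
\bibitem{cs} I. Chifan and T. Sinclair,
\emph{On the structural theory of $\mathrm{II}_1$ factors of negatively curved
groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 46 (2013).
\bibitem{cj} A. Connes and V. Jones,
\emph{A $\mathrm{II}_1$ factor with two nonconjugate Cartan subalgebras},
Bull. Amer. Math. Soc. 6 (1982).
\bibitem{fm} J. Feldman and C.~C. Moore,
\emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II},
Trans. Amer. Math. Soc. 234 (1977).
\bibitem{kechris} A.~S. Kechris,
\emph{Classical descriptive set theory}, Grad. Texts in Math. 156, Springer,
1995.
\bibitem{lb1} A. Le Boudec,
\emph{Groups acting on trees with almost prescribed local action},
Comment. Math. Helv. 91 (2016).
\bibitem{lb2} A. Le Boudec,
\emph{$C^*$-simplicity and the amenable radical}, Invent. Math. 209 (2017).
\bibitem{lb3} A. Le Boudec,
\emph{Simple groups and irreducible lattices in wreath products},
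Ergodic Theory Dynam. Systems 41 (2021).
\bibitem{solid} N. Ozawa,
\emph{Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem{kurosh} N. Ozawa,
\emph{A Kurosh-type theorem for type $\mathrm{II}_1$ factors},
Int. Math. Res. Not. 2006.
\bibitem{op1} N. Ozawa and S. Popa,
\emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan
subalgebra}, Ann. of Math. (2) 172 (2010).
\bibitem{op2} N. Ozawa and S. Popa,
\emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan
subalgebra, II}, Amer. J. Math. 132 (2010).
\bibitem{popa} S. Popa,
\emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions
of $w$-rigid groups. I}, Invent. Math. 165 (2006).
\bibitem{problems} S. Popa,
\emph{Some open problems in $W^*$-rigidity}, Paris, June 2013,
\texttt{www.math.ucla.edu/\~{}popa/ProblemsJune2013.pdf}.
\bibitem{pv1} S. Popa and S. Vaes,
\emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from
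arbitrary actions of free groups}, Acta Math. 212 (2014).
\bibitem{pv2} S. Popa and S. Vaes,
\emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from
arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).
\bibitem{sako} H. Sako,
\emph{The class $\mathcal S$ as an ME invariant}, Int. Math. Res. Not. 2009.
\bibitem{sv} A. Speelman and S. Vaes,
\emph{A class of $\mathrm{II}_1$ factors with many non conjugate Cartan
subalgebras}, Adv. Math. 231 (2012).
\bibitem{voiculescu} D. Voiculescu,
\emph{The analogues of entropy and of Fisher's information measure in free
probability theory. III. The absence of Cartan subalgebras},
Geom. Funct. Anal. 6 (1996).
\end{thebibliography}
\end{document}
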